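\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}

\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\V{\mathcal{V}}
\def\K{\mathcal{K}}
\def\C{\mathcal{C}}
\def\SS{\mathcal{S}}
\def\U{\mathcal{U}}
\def\N{\mathcal{N}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\B{\mathbb{B}}
\def\lb{\bar\ell}
\newcommand{\stp}[1]{\medskip\noindent{\bf Step #1:}}
\newcommand{\pf}[1]{\noindent{\it Proof of #1:}}

\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

\title[Sign-changing Yamabe solutions without symmetry]{Multiplicity of sign-changing solutions for the Yamabe equation on manifolds without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq 4$ with positive Yamabe invariant. We study the existence and multiplicity of sign-changing solutions of
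$$-\Delta_g u+\frac{n-2}{4(n-1)}S_gu=|u|^{\frac{4}{n-2}}u\quad\hbox{in }M.\eqno{(E)}$$
We prove that $(E)$ has infinitely many such solutions, with unbounded energy, whenever $g$ is locally conformally flat, and whenever $n\leq 9$ and $M$ is not simply connected. On an arbitrary manifold of dimension $4\leq n\leq 9$, the same holds for an open and dense set of Yamabe-positive metrics. No symmetry is assumed.

The solutions consist of a positive solution and of $k$ negative bubbles along one of its closed geodesics, for every large $k$. The equilibrium of the bubbles is read from a Pohozaev identity on balls whose radius is the square root of the concentration scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\geq3$, with scalar curvature $S_g$ and conformal Laplacian $L_g:=-\Delta_g+\frac{n-2}{4(n-1)}S_g$. We assume throughout that $g$ is Yamabe-positive, that is, that $L_g$ is coercive. The solutions of the Yamabe equation
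\begin{equation}\label{Y}
L_gu=|u|^{2^\star-2}u\quad\hbox{in }M,\qquad 2^\star:=\frac{2n}{n-2},
\end{equation}
are the critical points of
$$I(u):=\frac12\int_MuL_gu\,dv_g-\frac1{2^\star}\int_M|u|^{2^\star}dv_g .$$
A positive solution $v$ defines a metric $g_v:=v^{4/(n-2)}g$ of constant scalar curvature. One always exists, by the theorem completed by Aubin \cite{Au} and Schoen \cite{Sc}. Since $I$ is even, the subcritical version of \eqref{Y} has infinitely many solutions on every manifold. Whether this remains true at the critical exponent, and even whether \eqref{Y} has a single sign-changing solution, is a long-standing question.

Ding \cite{Di} found infinitely many sign-changing solutions on the round sphere. Further families are due to del Pino-Musso-Pacard-Pistoia \cite{DMPP} and Fern\'andez-Petean \cite{FP}. Clapp-Fern\'andez \cite{CF} treated manifolds on which a group of isometries acts with orbits of positive dimension. Without symmetry, Ammann-Humbert \cite{AH} obtained one sign-changing solution when $n\geq11$ and $g$ is not locally conformally flat, by minimizing the second conformal eigenvalue. See also Clapp-Pistoia-Tavares \cite{CPT}, who cover $n=10$ under an additional assumption. Premoselli-V\'etois \cite{PV} showed that the second eigenvalue has no minimizer near the round sphere when $3\leq n\leq10$. V\'etois \cite{Ve} obtained infinitely many solutions on locally conformally flat manifolds of dimension $n\geq7$, but for potentials strictly below $\frac{n-2}{4(n-1)}S_g$, which excludes \eqref{Y}.

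To our knowledge, no sign-changing solution of \eqref{Y} was known for a general metric in dimensions $n\leq9$, or for a general locally conformally flat metric. These are the two situations considered here.

\subsection{Multiplicity of sign-changing solutions}
Our first result holds for every metric in the stated classes.

\begin{theorem}\label{th:1}
Let $(M,g)$ be a closed connected Yamabe-positive manifold of dimension $n\geq4$. Suppose that
\begin{itemize}
\item either $g$ is locally conformally flat,
\item or $n\leq 9$ and $M$ is not simply connected.
\end{itemize}
Then \eqref{Y} has a sequence $(u_k)$ of sign-changing solutions with $I(u_k)\to+\infty$.
\end{theorem}

The topological assumption can be removed for generic metrics.

\begin{theorem}\label{th:2}
Let $M$ be a closed connected manifold of dimension $4\leq n\leq9$. The conclusion of Theorem \ref{th:1} holds on an open and dense subset, for the $C^\infty$ topology, of the set of Yamabe-positive metrics on $M$.
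\end{theorem}

Theorem \ref{th:1} and the result of Ammann-Humbert give the following.

\begin{coro}
If $M$ is not simply connected, $n\geq4$ and $n\neq10$, then \eqref{Y} has a sign-changing solution for every Yamabe-positive metric.
\end{coro}

We do not treat dimension $3$. We also leave open the existence of infinitely many solutions when $n\geq10$ and $g$ is not locally conformally flat, and for the exceptional metrics of Theorem \ref{th:2} on simply connected manifolds.

\subsection{Chains of bubbles}
Set $a:=n-2$, $p:=2^\star-1$, $\kappa:=(n(n-2))^{a/4}$ and $U(y):=\kappa(1+|y|^2)^{-a/2}$, so that $-\Delta U=U^p$ in $\R^n$. Put
$$A:=\int_{\R^n}U^p\,dy,\qquad I_*:=\frac1n\int_{\R^n}U^{p+1}dy,\qquad \zeta:=\sum_{j\geq1}j^{-a}.$$
A positive solution $v$ is \emph{nondegenerate} if $L_g-pv^{p-1}$ is invertible. A closed geodesic is \emph{nondegenerate} if it has no nonzero periodic normal Jacobi field. Both theorems follow from the next one.

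\begin{theorem}\label{th:3}
Let $n\geq4$, and suppose that $n\leq9$ or that $g$ is locally conformally flat. Assume one of the following:
\begin{itemize}
\item[(A)] $M$ is not simply connected;
\item[(B)] there is a nondegenerate positive solution $v$ such that $g_v$ has a nondegenerate simple closed geodesic.
\end{itemize}
Then, for every large integer $k$, equation \eqref{Y} has a sign-changing solution $u_k$. Along a subsequence, there are a positive solution $v$ and a simple closed geodesic $\gamma$ of $g_v$, of length $\ell_0$, such that $u_k\to v$ locally uniformly in $M\setminus\gamma$ and
$$I(u_k)=I(v)+kI_*+\Big(\frac{A\ell_0^{\,n-2}}{4\kappa\zeta}+o(1)\Big)k^{3-n}.$$
\end{theorem}

No nondegeneracy is needed in case (A). There, $v$ is a Yamabe minimizer and $\gamma$ is a shortest non-contractible loop of $g_v$.

\subsection{The Pohozaev identity at the scale $\sqrt\mu$}
The starting point is the blow-up analysis of Ghoussoub-Mazumdar-Robert \cite{GMR} for Hardy-Schr\"odinger equations. They control a blowing-up family pointwise, and evaluate the Pohozaev identity on a ball of radius $\sqrt\mu$, where $\mu$ is the concentration scale. This radius already appears in Devillanova-Solimini \cite{DS}. Two terms compete in the identity: a curvature term, and the interaction of the bubble with the weak limit. When curvature dominates and has the right sign, one gets compactness, and then multiplicity. When the weak limit dominates, the sign of the interaction is known in \cite{GMR} only for positive solutions.

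We use the second regime to produce solutions. For \eqref{Y}, the curvature term is $O(\mu^4)$ and the interaction is of order $\mu^{(n-2)/2}$, so the interaction dominates under the assumptions of Theorem \ref{th:3}. The identity then says that, at the center of a negative bubble, the field created by the rest of the solution must vanish together with its gradient. Other negative bubbles at distance comparable to $\sqrt\mu$ can cancel the positive weak limit. This leads to a closed chain of $k$ bubbles with $\mu\approx k^{-2}$.

On the round sphere, this is the configuration of \cite{DMPP}, whose nondegeneracy was studied by Musso-Wei \cite{MW}. Rings of bubbles were recently used for the Brezis-Nirenberg problem in a ball \cite{SWY,PRV}. In these constructions, symmetry leaves a bounded number of parameters. Here there are at least $(n+1)k$, the Hessian of the reduced energy is indefinite, and both $v$ and $\gamma$ may be degenerate. We handle this by comparing the chain with its inscribed polygons, and by applying Wa\.zewski's retraction principle.

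Several tools are borrowed. The use of the number of bubbles as a parameter, with weighted uniform norms, comes from Wei-Yan \cite{WY}. Local Pohozaev identities were used in reductions by Peng-Wang-Yan \cite{PWY}. Nonsymmetric chains of spikes were built for subcritical equations in \cite{AMW,DWY}. The reduction in Lemma \ref{lem:V} is that of Amann-Zehnder \cite{AZ}, and the penalization of an unstable geodesic follows White \cite{Wh}.

\subsection{Structure of the paper}
Section \ref{sec:setup} introduces the approximate solutions, and Section \ref{sec:point} corrects them with pointwise control. Sections \ref{sec:poho} and \ref{sec:energy} compute the gradient and the value of the reduced energy. Section \ref{sec:chain} studies almost minimizing chains. Theorems \ref{th:3} and \ref{th:1} are proved in Section \ref{sec:mult}, and Theorem \ref{th:2} in Section \ref{sec:gen}. Appendix A (Section \ref{sec:app}) determines the signature of the Hessian of a straight chain.

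\section{Setting up the construction}\label{sec:setup}
Until Section \ref{sec:mult}, the assumptions of Theorem \ref{th:3} are in force, so that $a\geq2$. We write $f(u):=|u|^{p-1}u$ and $\Phi(u):=|u|^{p+1}/(p+1)$. Orthogonality refers to $L^2(M,g)$. Constants $c,C>0$ are independent of $k$, and $o(1)$ refers to $k\to\infty$.

\subsection{The backgrounds}
In case (A), let $I_0$ be the minimum of $I$ on $\{u\neq0:\ I'(u)u=0\}$, and let $\K$ be the set of positive minimizers. They solve \eqref{Y}. Since $M$ is not a sphere, its Yamabe constant is strictly smaller than that of the sphere, so $\K$ is nonempty and compact in $C^\infty$ (see \cite{Au,Sc,LP,SY}).

\begin{lemma}\label{lem:V}
In case (A), $\K$ has a relatively compact open neighborhood $\V$ in a finite-dimensional manifold of smooth positive functions, and there are finite-dimensional spaces $\E_v\subset C^\infty(M)$, depending smoothly on $v$, such that for all $v\in\overline\V$:
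\begin{enumerate}
\item[(V1)] $L_gv-f(v)\in\E_v$;
\item[(V2)] if $\phi\perp\E_v$ and $L_g\phi-f'(v)\phi\in\E_v$, then $\phi=0$;
\item[(V3)] the $L^2$ pairing between $\E_v$ and $T_v\V$ is nondegenerate;
\item[(V4)] $I(v)\geq I_0$, with equality only if $v\in\K$.
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{lem:V}} Let $\tilde f$ be smooth, with bounded derivatives, and equal to $f$ near all values taken by elements of $\K$. Let $\E$ be spanned by the eigenfunctions of $L_g$ with eigenvalue at most $\sup|\tilde f'|+1$, and let $\Pi$ be the projection on $\E$. For $\xi\in\E$, the functional built with $\tilde f$ is uniformly convex on $\xi+\E^\perp$. Its minimizer $v(\xi)$ is smooth, depends smoothly on $\xi$, and satisfies $L_gv-\tilde f(v)\in\E$. We have $v(\Pi v)=v$ for $v\in\K$, so $\tilde f$ may be replaced by $f$ near $\Pi\K$.

Let $v\in\K$, and let $\dot v$ be the derivative of $v(\xi)$ at $\Pi v$ in the direction $\Pi v$. Then $\dot v-v\in\E^\perp$, the form $I''(v)$ is positive on $\E^\perp$, and $I''(v)[\dot v,\cdot]$ vanishes there. The corresponding derivative of $I'(v(\xi))v(\xi)$ is therefore
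$$I''(v)[\dot v,v]=I''(v)[\dot v,\dot v]\leq I''(v)[v,v]<0 .$$
Hence $\{\xi:\ I'(v(\xi))v(\xi)=0\}$ is a hypersurface near $\Pi\K$, transverse to $\Pi v$. Let $\V$ be a small neighborhood of $\K$ in its image, and set $\E_v:=\{q\in\E:\ q\perp v\}$.

Properties (V1) and (V4) are immediate, and (V3) follows from transversality. On $\E_v^\perp=\E^\perp\oplus\R v$, the form $I''(v)$ is positive definite on a hyperplane and negative at $v$. It is thus nondegenerate, which is (V2).\qed

\medskip
In case (B) we set $\K=\V:=\{v\}$, $\E_v:=\{0\}$ and $I_0:=I(v)$. Then (V1)--(V4) hold as well.

\subsection{The curves}
We write $\ell_v$ and $d_v$ for length and distance in the metric $g_v$. We define a class $\C$ of loops, a compact set $\SS$ of pairs $(v,\gamma)$, and a map $\pi:\C\to\R^m$.

In case (A), $\C$ is the class of non-contractible Lipschitz loops, $m=0$, and $\pi=0$. Let $\ell_0>0$ be the minimum of $\ell_v(\gamma)$ over $\K\times\C$, and let $\SS$ be the set of minimizing pairs, with $\gamma$ of constant speed. Each such $\gamma$ is a closed geodesic. It is simple, because a double point would split it into two shorter loops, one of which is non-contractible.

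In case (B), $\SS$ consists of the given pair $(v,\gamma)$, and $\ell_0:=\ell_v(\gamma)$. The class $\C$ consists of the normal graphs $\exp_\gamma y$ with $\|y\|_{W^{1,\infty}}<\delta_0$. With respect to the arc length of $\gamma$, the length element of such a graph is a smooth function of $(y,y')$ of the form
\begin{equation}\label{elem}
1+\tfrac12\big(|y'|^2-\langle {\rm R}y,y\rangle\big)+O\big((|y|+|y'|)^3\big),
\end{equation}
where ${\rm R}$ is the curvature operator along $\gamma$. Let $\psi_1,\dots,\psi_m$ be orthonormal eigenfields of $-\psi''-{\rm R}\psi$ for its negative eigenvalues $-\alpha_1,\dots,-\alpha_m$. Put $\pi_l:=\int\langle y,\psi_l\rangle$. By nondegeneracy, we can fix $K$ large and $\delta_0$ small so that
\begin{equation}\label{coer}
(\ell_v/\ell_0)^a+K|\pi|^2\geq1+c\|y\|_{H^1}^2\quad\hbox{on }\C .
\end{equation}
A geodesic graph with $|y|+|y'|$ small satisfies $|y''|\leq C(|y|+|y'|)$. Consequently, if $\|y\|_{W^{1,\infty}}$ is small and $T$ is a short interval, the minimizing geodesic joining the ends of the graph over $T$ is a graph $\tilde y$, with
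\begin{equation}\label{chord}
|T|\sup_T(|\tilde y|+|\tilde y'|)+\sup_T|y-\tilde y|\leq C\int_T(|y|+|y'|).
\end{equation}

\subsection{The bubbles}
We use conformal normal coordinates \cite{LP}. There are positive functions $\Lambda_x$, depending smoothly on $x\in M$, with $\Lambda_x(x)=1$ and $\nabla\Lambda_x(x)=0$, such that $g_x:=\Lambda_x^{4/a}g$ satisfies
$$\det g_x=1+O(|y|^{2n}),\qquad S_{g_x}=O(|y|^2)$$
in its normal coordinates $y$ at $x$. If $g$ is locally conformally flat, we take $g_x$ flat near $x$. The two normalizations determine the germ of $\Lambda_x$ in that case, so it again depends smoothly on $x$.

Let $h:=1/k$. Indices are taken in $\mathbb Z/k\mathbb Z$, and $|i-j|$ is the cyclic distance. Given $C_0>1$, a \emph{chain} is a point $z=(v,(x_i),(\mu_i))\in\V\times M^k\times(0,\infty)^k$ such that
$$C_0^{-1}h|i-j|<d_g(x_i,x_j)<C_0h|i-j|\quad(i\neq j),\qquad C_0^{-1}h^2<\mu_i<C_0h^2 .$$
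Let $U_\mu:=\mu^{-a/2}U(\cdot/\mu)$, and let $\chi$ be a radial cut-off function with small fixed support, equal to $1$ near $0$. In the coordinates at $x_i$, we define $V_i:=\Lambda_{x_i}\chi U_{\mu_i}$. We then set
$$V:=\sum_iV_i,\qquad W:=v-V,\qquad H_i:=v-\sum_{j\neq i}V_j,\qquad \tau_i:=\mu_i^{a/2}v(x_i).$$
Let $r_i:=h^2+d_g(\cdot,x_i)$. By conformal covariance,
\begin{equation}\label{Vi}
V_i\leq C(h/r_i)^a,\qquad L_gV_i=V_i^p+E_i,\qquad |E_i|\leq Ch^ar_i^{2-a}.
\end{equation}
In the locally conformally flat case, $E_i=0$ on a fixed neighborhood of $x_i$.

For a positive function $\lambda$, the squared distance of $\lambda^{4/a}g$ is $(\lambda(x)\lambda(x'))^{2/a}d_g(x,x')^2+O(d_g^4)$. Hence, at points where $r_j\geq ch$,
\begin{equation}\label{tail}
V_j=\kappa\,\tau_j\,v\,d_v(\cdot,x_j)^{-a}+O(h^ar_j^{2-a}),
\end{equation}
and the remainder has gradient $O(h^ar_j^{1-a})$ when $r_j$ is small.

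For a function $\phi$ on $M$, we write $\tilde\phi$ for $\phi/\Lambda_{x_i}$ read in the coordinates at $x_i$. Let
$$D_0:=y\cdot\nabla+\frac a2,\qquad D_\alpha:=\partial_\alpha\quad(1\leq\alpha\leq n).$$
The solutions of $-\Delta\phi=pU^{p-1}\phi$ that tend to $0$ at infinity are spanned by $D_0U,\dots,D_nU$ (see \cite{BE}). Fix a nonzero radial $\eta_0\geq0$ in $C^\infty_c(B_1)$, and set $\eta_\alpha:=\partial_\alpha\eta_0$. The matrix $(\int\eta_\alpha D_\beta U)$ is diagonal and invertible. We define functions $\eta_{i\alpha}$ on $M$ by
$$\int_M\eta_{i\alpha}\phi\,dv_g=\int_{\R^n}\eta_\alpha(y)\tilde\phi(\mu_iy)\,dy\quad\hbox{for all }\phi .$$
Their span does not depend on the choice of frames.

\section{Pointwise estimates}\label{sec:point}
Let $\varrho:=\min_ir_i$. Set $\Theta:=(h/\varrho)^4$ where $\varrho\leq h$, and $\Theta:=(h/\varrho)^{a-1}$ elsewhere. Our weights are
$$w_i:=\frac{h^a}{r_i(h+r_i)^{a-2}},\qquad w:=\sum_iw_i,\qquad w_*:=\sum_ir_i^{-2}w_i .$$
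Where $\varrho=r_i$, the function $r_j$ is comparable to $\varrho+h|i-j|$. Summing over $j$, we get
\begin{align*}
&w\leq C(h^2/\varrho+h|\ln h|),\quad w_*\geq ch^2\varrho^{-3},\quad |H_i|\leq C&&\hbox{if }\varrho=r_i\leq h,\\
&w\leq C\Theta\varrho(1+|\ln\varrho|),\quad w_*\geq c\Theta/\varrho,\quad V+\sum_j|E_j|\leq C\Theta&&\hbox{if }\varrho\geq h.
\end{align*}
In particular $ch^{a-1}\leq w\leq C$, $\Theta\leq Cw_*$, $|f'(W)|\leq C(1+\Theta)$, and
\begin{equation}\label{small}
(1+\Theta)w\leq C\big(h^4\varrho^{-2}+h|\ln h|+\varrho\big)w_*\leq Cw_* .
\end{equation}
The Green's function of $L_g$ is bounded by $Cd_g^{-a}$. Since $r_iw_i$ is nonincreasing and $r_i^{a-1}w_i$ is nondecreasing in $r_i$, Green's formula gives
\begin{equation}\label{green}
\|\phi/w\|_\infty\leq C\|L_g\phi/w_*\|_\infty .
\end{equation}
Finally, the error $R:=f(v)-L_gV-f(W)$ satisfies
\begin{equation}\label{R}
|R|\leq C\Theta .
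\end{equation}
This is clear where $\varrho\geq h$. Where $\varrho=r_i\leq h$, we have $f(W)+V_i^p=O(V_i^{p-1}+1)$. Moreover $|E_i|\leq C(h/r_i)^4$ there, because $a\leq7$ or $E_i=0$.

\begin{proposition}\label{prop:red}
For $k$ large, to every chain $z$ correspond a function $u=W+\phi$, numbers $c_{i\alpha}$ and $q\in\E_v$, with $u$ of class $C^1$ in $z$, such that
\begin{equation}\label{proj}
L_gu-f(u)=\sum_{i,\alpha}c_{i\alpha}\eta_{i\alpha}+q,\qquad \phi\perp\eta_{i\alpha},\qquad u-v\perp\E_v .
\end{equation}
They satisfy $|\phi|\leq Cw$, $|L_g\phi|\leq C\Theta$, $|c_{i\alpha}|\leq Ch^{2a}$, $|q|\leq C$, and
\begin{equation}\label{neck}
|\phi|+|\nabla\phi|\leq C_\sigma h|\ln h|\quad\hbox{where }\varrho\geq\sigma h,\hbox{ for each }\sigma>0 .
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop:red}} Let $\Pi_v$ be the projection on $\E_v$.

\stp{\ref{sec:point}.1} We claim that if
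$$L_g\phi-f'(W)\phi=G+\sum c_{i\alpha}\eta_{i\alpha}+q',\qquad\phi\perp\eta_{i\alpha},\qquad q'\in\E_v,$$
then
\begin{equation}\label{lin}
\|\phi/w\|_\infty+h^{-2a}\max|c_{i\alpha}|+h^{1-a}|q'|\leq C\big(\|G/w_*\|_\infty+h^{1-a}|\Pi_v\phi|\big).
\end{equation}
If not, there is a sequence with $k\to\infty$ along which the left side equals $1$ and the bracket tends to $0$. We examine three regions.

\smallskip\noindent{\it The cores.} Take any sequence of indices $i$. Along a subsequence, $\tilde\phi(\mu_i\cdot)$ converges locally to a function $\hat\phi$, and $\mu_i^{-a}c_{i\alpha}\to\hat c_\alpha$, with
$$|\hat\phi|\leq\frac{C}{1+|y|},\qquad-\Delta\hat\phi-pU^{p-1}\hat\phi=\sum_\alpha\hat c_\alpha\eta_\alpha,\qquad\int\eta_\alpha\hat\phi=0 .$$
Testing with $D_\beta U$ gives $\hat c_\alpha=0$, and then $\hat\phi=0$. Hence $h^{-2a}\max|c_{i\alpha}|\to0$, and $\phi/w\to0$ uniformly on $\{\varrho\leq Nh^2\}$ for each $N$.

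\smallskip\noindent{\it The far region.} We have $h^{1-a}w_*\leq h\sum r_i^{1-n}$, which is bounded in $L^s$ for $1<s<\frac n{n-1}$. By \eqref{small}, $|L_g\phi|\leq Cw_*$, so $h^{1-a}\phi$ is bounded in $W^{2,s}$. Along a subsequence, $v$ converges in $\overline\V$ and the points $x_i$ accumulate on a Lipschitz curve. Away from this null set, $W-v\to0$. Thus any limit $(\hat\phi,\hat q)$ of $h^{1-a}(\phi,q')$ satisfies $L_g\hat\phi-f'(v)\hat\phi=\hat q\in\E_v$ on $M$, with $\hat\phi\perp\E_v$. By (V2), it vanishes. Hence $h^{1-a}|q'|\to0$, and $\phi/w\to0$ uniformly on $\{\varrho\geq1/N\}$ by local elliptic estimates.

\smallskip\noindent{\it The intermediate region.} On $\{Nh^2\leq\varrho\leq1/N\}$, estimate \eqref{small} gives $|f'(W)\phi|\leq(C/N+o(1))w_*$.

\smallskip
Letting $N\to\infty$, we obtain $\|L_g\phi/w_*\|_\infty\to0$. By \eqref{green}, this contradicts the normalization and proves \eqref{lin}. The linear problem with prescribed $G$ and $\Pi_v\phi$ is Fredholm of index zero, so it is uniquely solvable.

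\stp{\ref{sec:point}.2} By (V1), system \eqref{proj} is the linear problem with
$$G=-R+f(W+\phi)-f(W)-f'(W)\phi,\qquad q'=q-L_gv+f(v),$$
and $\Pi_v\phi=\Pi_vV=O(h^{a-1})$. For fixed $C_1$ and $|\phi|\leq C_1w$, we have
$$|f'(W+\phi)-f'(W)|\,w=o(1)\,w_*$$
uniformly. Indeed, $\phi/W\to0$ in the cores, $\phi\to0$ in the far region, and \eqref{small} applies in between. By \eqref{R} and \eqref{lin}, the contraction principle gives a unique solution with $|\phi|\leq C_1w$, for $C_1$ large. The implicit function theorem gives the $C^1$ dependence. The bounds on $c_{i\alpha}$ and $q$ follow from \eqref{lin}, and the equation then gives $|L_g\phi|\leq C\Theta$.

\stp{\ref{sec:point}.3} It remains to bound the gradient. We have
$$\Theta\leq C\sum_j\Big((h/r_j)^4\,{\bf 1}_{\{r_j\leq h\}}+h^2(h+r_j)^{-2}\Big).$$
The first function in the bracket has integral $O(h^n|\ln h|)$. Differentiating Green's formula at a point where $\varrho\geq\sigma h$, we get
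$$|\nabla\phi|\leq C_\sigma\sum_j\big(h^n|\ln h|\,r_j^{1-n}+h^2r_j^{-1}\big)\leq C_\sigma h|\ln h| .$$
This proves \eqref{neck} and the proposition.\qed

\section{The Pohozaev identity around each bubble}\label{sec:poho}
The reduced energy is the $C^1$ function $F(z):=I(u)$. With $J:=\lfloor k^{9/10}\rfloor$, we compare it with
$$F_0(z):=A\sum_i\tau_i-A\kappa\sum_i\sum_{j=1}^J\frac{\tau_i\tau_{i+j}}{d_v(x_i,x_{i+j})^a}.$$

\begin{proposition}\label{prop:poho}
For $k$ large, if $z$ is a critical point of $F$, then $u$ solves \eqref{Y}. Moreover, for every chain and every $i$,
\begin{equation}\label{grad}
|\mu_i\partial_{\mu_i}(F-F_0)|+|\nabla_{x_i}(F-F_0)|\leq Ch^{a+4/5}.
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop:poho}} Fix $i$ and write $\mu=\mu_i$. For $\beta=0$, a dot denotes $\mu_i\partial_{\mu_i}$. For $\beta\geq1$, it denotes the derivative when $x_i$ moves in the $\beta$-th direction and carries a parallel frame.

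\stp{\ref{sec:poho}.1} The integral $\int\eta_\alpha(y)\mu^{a/2}(\tilde\phi-U_\mu)(\mu y)\,dy$ does not depend on $z$. We differentiate it. Since $\dot u\perp\E_v$, and $\dot\phi\perp\eta_{j\alpha}$ for $j\neq i$, equation \eqref{proj} gives
\begin{equation}\label{dotF}
\dot F=-\sum_\alpha c_{i\alpha}\int\eta_\alpha(y)\big[(D_\beta+D')(\tilde\phi-U_\mu)\big](\mu y)\,dy-\sum_{j\neq i,\,\alpha}c_{j\alpha}\int_M\eta_{j\alpha}\dot V_i\,dv_g .
\end{equation}
Here $D'=0$ if $\beta=0$. Otherwise $D'=O(|y|^2)\nabla+O(|y|)$, because $g_x-g$ vanishes to second order at $x$ and the frame is parallel. On the support of $\eta_{j\alpha}$, the function $|\dot V_i|$ is at most $C|i-j|^{-a}$ if $\beta=0$, and at most $Ch^{-1}|i-j|^{-a}$ otherwise. By elliptic estimates, $\tilde\phi(\mu\,\cdot)$ is bounded in $C^1(B_1)$.

Multiply \eqref{dotF} by $\mu^{a/2}$ if $\beta=0$, and by $\mu^{a/2+1}$ otherwise. The result is
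$$c_{i\beta}\int\eta_\beta D_\beta U\,dy+o(1)\max|c_{j\alpha}|.$$
At a critical point, all the $c_{j\alpha}$ therefore vanish. We then vary $v$ and differentiate the constraint $u-v\perp\E_v$. This gives
$$0=\int_Mq\dot u\,dv_g=\int_Mq\dot v\,dv_g+O\big(|q|\,|\dot v|\,\|u-v\|_{L^1}\big)\quad\hbox{for all }\dot v\in T_v\V .$$
Since $\|u-v\|_{L^1}\to0$, (V3) yields $q=0$. This proves the first assertion.

\stp{\ref{sec:poho}.2} Let $\B_i:=\{|y|<h/(10C_0)\}$ in the coordinates at $x_i$. Its radius is comparable to $\sqrt\mu$. We claim that
\begin{equation}\label{poho}
\int_{\B_i}\big(L_{g_{x_i}}\tilde u-f(\tilde u)\big)D_\beta\tilde u\,dy=-A\mu^{a/2}D_\beta\tilde H_i(0)+O(h^{a+1}|\ln h|).
\end{equation}
Write $L_{g_{x_i}}=-\Delta+\mathcal A$, where $\Delta$ is Euclidean and $\mathcal A=O(|y|^2)\nabla^2+O(|y|)\nabla+O(|y|^2)$. On $\B_i$ we have $|\nabla^l\tilde H_i|\leq Ch^{-l}$ for $l\leq3$. Also $|L_gH_i|\leq C$ by \eqref{Vi}, so $|\Delta\tilde H_i|\leq C$.

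The function $\psi:=\tilde H_i+\tilde\phi=\tilde u+U_\mu$ is bounded, and $|L_{g_{x_i}}\psi|\leq C\varrho^{-2}$. Hence $|\nabla\psi|\leq C/\varrho$, and the averages of $|\nabla^2\psi|$ on balls of radius $\varrho/10$ are $O(\varrho^{-2})$. It follows that
\begin{equation}\label{L1}
\int_{\B_i}(1+|\mathcal A\psi|)\big(|D_\beta\tilde u|+|D_\beta\tilde W|\big)dy\leq C\int_{\B_i}h^a\varrho^{-a-1}dy\leq Ch^{a+1}.
\end{equation}

\smallskip\noindent{\it The curvature term.} In the locally conformally flat case, $\mathcal A=0$. Otherwise $a\leq7$. Since $U_\mu$ is radial, $\mathcal AU_\mu=(S^{(2)}+O(|y|^3))U_\mu$, where $S^{(2)}$ is a quadratic form in $y$. For $\beta\geq1$, the function $S^{(2)}U_\mu D_\beta U_\mu$ is odd. For every $\beta$ we thus get
$$\Big|\int_{\B_i}\mathcal AU_\mu\,D_\beta U_\mu\,dy\Big|\leq C\int_{\B_i}|y|^2U_\mu^2\,dy\leq C(h^{a+4}+h^8)|\ln h| .$$
Also $\int_{\B_i}|\mathcal AU_\mu||D_\beta\psi|\,dy\leq Ch^{a+3}$. With \eqref{L1} and $a+1\leq 8$, this gives
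$$\int_{\B_i}\mathcal A\tilde u\,D_\beta\tilde u\,dy=O(h^{a+1}|\ln h|).$$

\smallskip\noindent{\it The boundary terms.} By the Pohozaev identity, $\int_{\B_i}f(\tilde u)D_\beta\tilde u$ is the integral over $\partial\B_i$ of $\Phi(\tilde u)(y\cdot\nu)$ or of $\Phi(\tilde u)\nu_\beta$. This is $O(h^{a+1})$, because $\tilde u$ is bounded there. The same holds for $\int_{\B_i}U_\mu^pD_\beta U_\mu$.

Likewise, $\int_{\B_i}(-\Delta\tilde u)D_\beta\tilde u$ is the integral over $\partial\B_i$ of terms $\nabla\tilde u\,\nabla\tilde u$ and $\tilde u\,\nabla\tilde u$ with bounded coefficients. On $\partial\B_i$ we have $|\tilde W|+|\nabla\tilde W|\leq C/h$. By \eqref{neck}, we may replace $\tilde u$ by $\tilde W=\tilde H_i-U_\mu$ at a cost $O(h^{a+1}|\ln h|)$. Returning to the interior and using \eqref{L1}, we find
$$\int_{\B_i}(-\Delta\tilde W)D_\beta\tilde W\,dy=-\int_{\B_i}U_\mu^p\,D_\beta\tilde H_i\,dy+O(h^{a+1}).$$
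We expand $D_\beta\tilde H_i$ at $0$. Its value is $O(h^{-1})$, its linear part integrates to zero, and its second derivatives are $O(h^{-3})$. Since
\begin{equation}\label{mom}
\int_{\B_i}U_\mu^p\,dy=A\mu^{a/2}+O(h^n),\qquad\int_{\B_i}|y|^2U_\mu^p\,dy=O(h^{n+2}|\ln h|),
\end{equation}
claim \eqref{poho} follows.

\stp{\ref{sec:poho}.3} We insert $|c_{j\alpha}|\leq Ch^{2a}$ in \eqref{dotF}. Discarding $D'$ and the last sum, and replacing $\tilde\phi-U_\mu$ by $\tilde u$, costs $O(h^{a+2}+h^{2a-1})=O(h^{a+1})$. By \eqref{proj} and \eqref{L1}, $-\dot F$ is then the left side of \eqref{poho} up to $O(h^{a+1})$. Up to errors $O(h^{a+1}|\ln h|)$, we obtain
$$\mu_i\partial_{\mu_i}F=\frac a2A\mu_i^{a/2}H_i(x_i),\qquad\nabla_{x_i}F=A\mu_i^{a/2}\nabla H_i(x_i).$$
For $|i-j|\leq J$ we use \eqref{tail}, whose remainders contribute $O(h^{a+1}|\ln h|)$. The bubbles with $|i-j|>J$ contribute $O(h^aJ^{1-a}+h^{a-1}J^{-a})=O(h^{a+4/5})$. What remains is the derivative of $F_0$. This proves \eqref{grad}.\qed

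\section{Expansion of the energy}\label{sec:energy}
We parametrize the curves of $\SS$ by $\R/\mathbb Z$. We say that a sequence of chains \emph{converges} to $(v_\infty,\gamma)\in\SS$ if
$$v\to v_\infty,\qquad\max_id_g\big(x_i,\gamma(i/k)\big)\to0,\qquad\frac1k\sum_i\Big|k^a\tau_i-\frac{\ell_0^a}{2\kappa\zeta}\Big|\to0,$$
for some choice of origin on $\gamma$.

\begin{proposition}\label{prop:energy}
There is a continuous function $\omega_1$ on $\SS$, depending on $\gamma$ only through its image, such that along any sequence converging to $(v_\infty,\gamma)$,
$$F=I(v)+kI_*+A\sum_i\tau_i-A\kappa\sum_{i<j}\frac{\tau_i\tau_j}{d_v(x_i,x_j)^a}+h^a\big(\omega_1(v_\infty,\gamma)+o(1)\big).$$
\end{proposition}

\pf{Proposition \ref{prop:energy}} Put $\hat I(\varphi):=I(v+\varphi)-I(v)-I'(v)\varphi$. By (V1) and \eqref{proj}, we have $F=I(v)+\hat I(\phi-V)$.

\stp{\ref{sec:energy}.1} We have
$$\hat I(-V)=\frac12\sum_{i,j}\int_M(V_i^p+E_i)V_j\,dv_g-\int_MG\,dv_g,\qquad G:=\Phi(W)-\Phi(v)+f(v)V .$$
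On $\B_i$,
$$G=\Phi(V_i)-V_i^pH_i+O(V_i^{p-1}+V_i+1),$$
and the remainder has integral $O(h^n|\ln h|)$. By \eqref{mom} and Taylor's formula, the following hold up to errors of the same size:
\begin{gather*}
\frac12\int_MV_i^{p+1}-\int_{\B_i}\Phi(V_i)=I_*,\qquad\int_{\B_i}V_i^pH_i=A\mu_i^{a/2}H_i(x_i),\\
\sum_{j\neq i}\int_MV_i^pV_j=A\mu_i^{a/2}\sum_{j\neq i}V_j(x_i).
\end{gather*}
For the last formula outside $\B_i$, we used $V_i^p\leq C(h/r_i)^{n+2}$ and the fact that $V$ has bounded averages on balls of radius $h$. The errors add up to $O(h^{a+1}|\ln h|)$.

It remains to find the limit of $h^{-a}(T_1+T_2+T_3+T_4)$, where
\begin{gather*}
T_1:=-\frac A2\sum_{i\neq j}\Big(\mu_i^{a/2}V_j(x_i)-\frac{\kappa\tau_i\tau_j}{d_v(x_i,x_j)^a}\Big),\qquad T_2:=\frac12\int_MV\sum_iE_i\,dv_g,\\
T_3:=-\int_{M\setminus\bigcup\B_i}G\,dv_g,\\
T_4:=\int_M\Big(R\phi+\frac12\phi L_g\phi-\Phi(W+\phi)+\Phi(W)+f(W)\phi\Big)dv_g .
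\end{gather*}
Here $T_4=\hat I(\phi-V)-\hat I(-V)$.

\stp{\ref{sec:energy}.2} On $\B_i$, the integrands of $T_2$ and $T_4$ are $O(\Theta+V)$, apart from $\frac12E_iV_i$. The $O(\Theta+V)$ terms contribute $O(h^{a+1}|\ln h|)$ in total.

The sum $\sum_i\int_{\B_i}E_iV_i$ vanishes in the locally conformally flat case. It is $O((h^{a+3}+h^7)|\ln h|)=o(h^a)$ if $n\leq8$. If $n=9$, it equals
$$\sum_i\mu_i^4\int_{\R^n}S^{(2)}_{x_i}U^2\,dy+o(h^7),$$
where $S^{(2)}_{x_i}$ is the quadratic form of Step \ref{sec:poho}.2. After division by $h^7$, this is a Riemann sum. It converges to a continuous function of $(v_\infty,\gamma)$.

\stp{\ref{sec:energy}.3} Outside $\bigcup\B_i$, the integrands of $T_2,T_3,T_4$ are $O(\Theta^2)$. For $\lambda\geq h$, the set $\{\varrho\leq\lambda\}$ has volume $O(\lambda^{n-1})$. Using also \eqref{tail}, we see that the part of these integrals where $\varrho\leq\lambda$, and the terms of $T_1$ with $h|i-j|\leq\lambda$, are bounded by
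\begin{equation}\label{dom}
Ch^{2a-2}\int_{ch}^{2\lambda}r^{2-a}dr .
\end{equation}
If $a\geq3$, this is $o(h^a)$ for every fixed $\lambda$, and the proof is complete.

Let $a=2$. Then \eqref{dom} is $O(\lambda h^2)$, so it suffices to pass to the limit away from $\gamma$, and away from the diagonal in $T_1$. The term $h^{-2}T_1$ is a double Riemann sum. The functions $V/h$, $\sum E_i/h$ and $R/h$ converge locally uniformly in $M\setminus\gamma$ to limits $V_\infty$, $E_\infty$, $R_\infty$. These are given by integrals over $\gamma$, and are $O(1/d_g(\cdot,\gamma))$. As in Step \ref{sec:point}.1, $\phi/h$ converges to the solution of
$$L_g\phi_\infty-f'(v_\infty)\phi_\infty+R_\infty\in\E_{v_\infty},\qquad\phi_\infty-V_\infty\perp\E_{v_\infty},$$
which is unique by (V2). By the equation, $L_g\phi/h$ also converges away from $\gamma$. Hence the integrands divided by $h^2$ converge locally uniformly in $M\setminus\gamma$. Their limits depend continuously on $(v_\infty,\gamma)$. Since \eqref{dom} is uniform, so do their integrals. This proves the proposition.\qed

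\section{Almost minimizing chains}\label{sec:chain}
Define $\omega_2:=0$ if $a\geq3$. If $a=2$, define
$$\omega_2(v,\gamma):=\frac12\iint_{(\R/\mathbb Z)^2}\Big(\frac{\ell_0^2}{d_v(\gamma(\lambda),\gamma(\lambda'))^2}-\frac1{|\lambda-\lambda'|^2}\Big)d\lambda\,d\lambda'-2 ,$$
where the integrand vanishes near the diagonal. Let $c_0:=A\ell_0^a/(4\kappa\zeta)$ and $\omega:=\omega_1/c_0-\omega_2/\zeta$. We extend $\omega$ continuously to the product of $\overline\V$ with the space of compact subsets of $M$, endowed with the Hausdorff distance. In case (B) we extend it as a constant. For $(v,\gamma)\in\V\times\C$, we set
$$\M_k(v,\gamma):=\frac{k^a}{c_0}\big(I(v)-I_0\big)+k\Big(\frac{\ell_v(\gamma)}{\ell_0}\Big)^a+Kk|\pi(\gamma)|^2+\omega(v,\gamma),\qquad m_k:=\inf\M_k .$$
Note that $m_k\leq k+C$.

Consider $z=(v,(x_i),(\mu_i))$ with $0<\ell_i:=d_v(x_i,x_{i+1})<4\ell_0/k$. Let $P$ be the closed $g_v$-geodesic polygon with vertices $x_i$. Let $\ell$ be its length, and $\lb:=\ell/k$. We define $s,t\in\R^k$ and, when $P\in\C$, the excess $e\geq0$ by
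$$\ell_i=\lb(1+s_i),\qquad\tau_i=\frac{\lb^{\,a}}{2\kappa\zeta}(1+t_i),\qquad e:=\M_k(v,P)-m_k .$$
Thus $\sum s_i=0$. We also write
\begin{equation}\label{bij}
d_v(x_i,x_{i+j})=j\lb\,(1+\sigma_{ij}-b_{ij}),\qquad\sigma_{ij}:=\frac{s_i+\dots+s_{i+j-1}}j,\qquad B_j:=\sum_ib_{ij}.
\end{equation}
Then $b_{ij}\geq0$ and $b_{i1}=0$. We denote by $|\cdot|$ the Euclidean norm of $\R^k$, without normalization, so that $|\sigma_{\cdot j}|\leq|s|$. For small $\delta>0$, we work in the open set
$$\U:=\{z:\ P\in\C,\ \ e+|t|^2+|s|^2<\delta^2\}.$$
From now on, constants are also independent of $\delta$, and $k$ is large depending on $\delta$.

\begin{lemma}\label{lem:geo}
For some $C_0$, the elements of $\U$ are chains. Any sequence of them with $k\to\infty$ has a subsequence converging to a point of $\SS$. The subset $\{e+|t|^2+|s|^2\leq\delta^2/2\}$ of $\U$ is compact. Moreover, for some fixed $\lambda_0>0$ and uniformly on $\U$,
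\begin{align}
&aB_j\leq e+o(1)&&\hbox{for }1\leq j\leq J+1,\label{Bj}\\
&d_v(x_i,x_{i+j})=j\lb+O(k^{-1/2})&&\hbox{for }1\leq j\leq\lambda_0k .\label{mid}
\end{align}
Finally, there is $z_0\in\U$ with $t=0$, $\pi(P)=0$ and $e+|s|=o(1)$.
\end{lemma}

\pf{Lemma \ref{lem:geo}} The arc of $P$ from $x_i$ to $x_{i+j}$ has length $j\lb+O(k^{-1/2})$, by the Cauchy-Schwarz inequality.

In case (A), the bound $\M_k(v,P)\leq k+C$ gives $I(v)\to I_0$ and $\ell\leq\ell_0+o(1)$. By (V4) and Ascoli's theorem, a subsequence of $(v,P)$ converges uniformly to a point of $\SS$, and $\ell\to\ell_0$. Comparing $P$ with any other loop of $\C$ for the same $v$, we see that no such loop is shorter than $\ell-C/k$. Replacing a short arc by its chord preserves the homotopy class, so \eqref{mid} follows.

In case (B), \eqref{coer} gives $\|y\|_{H^1}\leq C\delta k^{-1/2}$ for the graph $y$ of $P$. Applying \eqref{chord} to each side gives $\|y\|_{W^{1,\infty}}\leq C\delta<\delta_0/2$. The convergence and \eqref{mid} follow from \eqref{elem}.

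In both cases $v$ stays in a compact subset of $\V$, and limits of the polygons $P$ remain in $\C$. This gives the compactness assertion.

We prove \eqref{Bj}. Starting from $x_i$, replace $\lfloor k/j\rfloor$ consecutive blocks of $j$ sides by their chords. The average over $i$ of the length saved is $\frac jk\lfloor\frac kj\rfloor\lb B_j$. So one of the resulting polygons $P'$ satisfies
$$\ell_v(P')\leq\ell-(1-j/k)\,\lb B_j .$$
It belongs to $\C$, and it is at Hausdorff distance $O(Jh)=o(1)$ from $P$. In case (B), \eqref{chord} also gives $\sqrt k\,|\pi(P)-\pi(P')|\leq CJh$. The inequality $\M_k(v,P')\geq m_k$ therefore reads
$$k(\ell/\ell_0)^a-k\big(\ell_v(P')/\ell_0\big)^a\leq e+o(1),$$
which gives \eqref{Bj}. In particular $B_j\leq\delta^2$.

The lower bound $d_g(x_i,x_{i+j})\geq cjh$ follows from \eqref{Bj} for $j\leq J$, and from \eqref{mid} for $J<j\leq\lambda_0k$. For $\lambda_0k<j\leq k/2$, it holds because the curves of $\SS$ are simple. Hence the elements of $\U$ are chains.

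To construct $z_0$, take $(v,\gamma)$ with $\M_k(v,\gamma)\leq m_k+1/k$; in case (B), take the given pair. Cut $\gamma$ into $k$ arcs of equal length, let $x_i$ be their ends, and set $t=0$. By minimality, $e=o(1)$ and $\ell_v(\gamma)-\ell=o(1/k)$. Since $\ell_i\leq\ell_v(\gamma)/k$ for all $i$, we get $\sum|s_i|=o(1)$.\qed

\medskip
On $E:=\{(t,s)\in\R^k\times\R^k:\ \sum s_i=0\}$, consider the quadratic form
$$Q(t,s):=\sum_{j\geq1}j^{-a}\sum_i\Big(t_it_{i+j}-a(t_i+t_{i+j})\sigma_{ij}+\frac{a(a+1)}2\sigma_{ij}^2\Big).$$
The following lemma is proved in Section \ref{sec:app}.

\begin{lemma}\label{lem:Q}
There is a $Q$-orthogonal decomposition $E=E_1\oplus E_2$, with projections bounded uniformly in $k$, such that $Q\geq c|\cdot|^2$ on $E_1$ and $Q\leq-c|\cdot|^2$ on $E_2$. For $(t,s)\in E_1$, the mean-zero solution of $\nu_{i+1}-\nu_i=s_i$ satisfies $|\nu|\leq C|s|$.
\end{lemma}

Let $\Pi_1$ be the projection on $E_1$, and let $X:=E_1\times\R^m$. On $\U$ we define
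$$\Xi(z):=\big(\Pi_1(t,s),\sqrt k\,\pi(P)\big)\in X,\qquad\F:=\frac{k^a}{c_0}\big(F-I_0-kI_*\big)-m_k .$$
The next proposition shows that the energy controls everything except $\Xi$.

\begin{proposition}\label{prop:lower}
We have $\F(z_0)=o(1)$. On $\U$,
\begin{equation}\label{lower}
\F\geq c\big(e+|t|^2+|s|^2\big)-C|\Xi|^2-C\delta^3 .
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop:lower}} We have $k^aF_0/c_0=(\ell/\ell_0)^a\mathcal B/\zeta$, where
\begin{equation}\label{calB}
\mathcal B:=2\zeta\sum_i(1+t_i)-\sum_{j=1}^Jj^{-a}\sum_i\frac{(1+t_i)(1+t_{i+j})}{(1+\sigma_{ij}-b_{ij})^a}.
\end{equation}
We expand, using $\sum_i\sigma_{ij}=0$, $B_j\leq\delta^2$ and $J^{1-a}\sum|t_i|=o(1)$:
$$\mathcal B=\zeta k+k\sum_{j>J}j^{-a}-a\sum_{j=2}^Jj^{-a}B_j-Q(t,s)+O(\delta^3)+o(1).$$
At $z_0$, the term $O(\delta^3)$ is $o(1)$.

The pairs absent from $F_0$ satisfy
$$\sum_{i<j,\ |i-j|>J}(1+t_i)(1+t_j)\Big(\frac{\lb}{d_v(x_i,x_j)}\Big)^a=k\sum_{j>J}j^{-a}+\omega_2+o(1)$$
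along converging sequences. Indeed, by \eqref{mid}, the terms with $|i-j|\leq\lambda_0k$ differ from $|i-j|^{-a}$ by $O(k^{3/2}J^{-2})=o(1)$ in total. The other terms form a Riemann sum if $a=2$, and are negligible if $a\geq3$.

Proposition \ref{prop:energy} and Lemma \ref{lem:geo} now give, uniformly on $\U$,
$$\F=e-Kk|\pi(P)|^2-\frac a\zeta\sum_{j=2}^Jj^{-a}B_j-\frac1\zeta Q(t,s)+O(\delta^3)+o(1).$$
By \eqref{Bj}, we have $\frac a\zeta\sum_{j=2}^Jj^{-a}B_j\leq(1-1/\zeta)e+o(1)$. Both assertions follow, the second one by Lemma \ref{lem:Q}.\qed

\medskip
The variable $\Xi$ is controlled by the gradient instead. Let $\mathcal Q$ be the bilinear form on $X$ given by $\frac2\zeta Q$ on $E_1$ and by $\frac a{\ell_0}{\rm diag}(\alpha_1,\dots,\alpha_m)$ on $\R^m$. It is uniformly positive definite.

\begin{proposition}\label{prop:field}
There are smooth vector fields $Y_\xi$ on $\U$, linear in $\xi\in X$, such that
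\begin{equation}\label{field}
d\Xi(Y_\xi)=\xi+O(\delta^2|\xi|),\qquad d\F(Y_\xi)=-\mathcal Q(\Xi,\xi)+O(\delta^2|\xi|).
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop:field}} Write $\xi=(\xi^t,\xi^s,\xi^\pi)$, and assume $|\xi|=1$. Let $\nu$ be given by Lemma \ref{lem:Q}, with $\nu_{i+1}-\nu_i=\xi_i^s$. Let ${\bf t}_i$ be the $g_v$-unit vector at $x_i$ pointing to $x_{i+1}$. In case (B), let $\psi:=\sum\xi^\pi_l\psi_l$, and let $\hat\psi$ be the vector field generating $y\mapsto y+\epsilon\psi$ near $\gamma$. In case (A), let $\hat\psi:=0$. We define $Y_\xi$, denoted by a dot, by
$$\dot v=0,\qquad\dot t=\xi^t,\qquad\dot x_i=\lb\,\nu_i{\bf t}_i+k^{-1/2}\hat\psi(x_i).$$
By linearity, we may treat the two displacements separately.

\stp{\ref{sec:chain}.1} {\it The tangential displacement.} Let $j\leq J$. Let $\vartheta$ and $\vartheta'$ be the angles that the oriented chord from $x_i$ to $x_{i+j}$ makes with ${\bf t}_i$ and ${\bf t}_{i+j}$. In the triangles $x_ix_{i+1}x_{i+j}$ and $x_ix_{i+j}x_{i+j+1}$, the defects in the triangle inequality are at most $j\lb b_{ij}$ and $(j+1)\lb b_{i,j+1}$. Their nonzero sides have length between $\lb/2$ and $o(1)$. Comparison with triangles of constant curvature gives
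$$(1-\cos\vartheta)+(1-\cos\vartheta')\leq Cj(b_{ij}+b_{i,j+1}).$$
By the first variation formula, the derivative of $d_v(x_i,x_{i+j})$ is
$$\lb(\nu_{i+j}-\nu_i)+O\big(j\lb(b_{ij}+b_{i,j+1})\big).$$
Summing over $i$ and using $B_j\leq\delta^2$, we obtain
$$k\dot\ell=O(\delta^2),\qquad|\dot s-\xi^s|=O(\delta^2),\qquad\sum_i|\dot b_{ij}|=O(\delta^2).$$
Moreover $\sqrt k\,|\dot\pi|\leq Ck^{-1/2}\sum|\dot x_i|=o(1)$.

\stp{\ref{sec:chain}.2} {\it The normal displacement, in case (B).} Consider a side or a chord, which is a graph $\tilde y$ over an interval $T$. By \eqref{elem}, its length has derivative
$$k^{-1/2}\int_T\Big(\langle\tilde y',\psi'\rangle-\langle{\rm R}\tilde y,\psi\rangle+O(|\tilde y|^2+|\tilde y'|^2)\Big).$$
Since $\|y\|_{H^1}\leq Ck^{-1/2}$, we get
$$k\dot\ell=-\sum_l\alpha_l\xi^\pi_l\sqrt k\,\pi_l(P)+o(1),\qquad|\dot s|=o(1).$$
An arc and its chord have the same ends. We integrate by parts in the difference of their first variations, and use \eqref{chord}. For $j\leq J$ this gives
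$$\sum_i|\dot b_{ij}|\leq C\sqrt k\,\big(jh\|y\|_{H^1}+\|y\|_{H^1}^2\big)+o(1)=o(1).$$
On each side, the variation of $P$ is the Jacobi field with the prescribed end values. Hence $\sqrt k\,\dot\pi=\xi^\pi+o(1)$.

\stp{\ref{sec:chain}.3} The two steps prove the first formula in \eqref{field}. For the second one, note that $\sum_i(|\dot\mu_i|/\mu_i+|\dot x_i|)\leq C\sqrt k$. By \eqref{grad}, $k^a(\dot F-\dot F_0)=O(k^{1/2-4/5})=o(1)$. Since $\mathcal B=\zeta k(1+o(1))$, it follows that
$$\dot\F=(1+o(1))\frac a{\ell_0}k\dot\ell+(1+o(1))\frac{\dot{\mathcal B}}\zeta+o(1).$$
Differentiating \eqref{calB}, and using $\sum_i\dot\sigma_{ij}=0$ with the bounds on $\dot b_{ij}$, we get
$$\dot{\mathcal B}=-2Q\big((t,s),(\xi^t,\xi^s)\big)+O(\delta^2).$$
By $Q$-orthogonality, $(t,s)$ may be replaced here by $\Pi_1(t,s)$. This proves \eqref{field}.\qed

\section{Proof of multiplicity}\label{sec:mult}
\noindent{\bf Proof of Theorem \ref{th:3}:} Let $r:=\epsilon_0\delta$. By \eqref{lower} and Lemma \ref{lem:geo}, we can fix $\epsilon_0>0$ such that
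$$\N':=\{z\in\U:\ \F\leq r^2,\ |\Xi|\leq3r\}$$
is compact for $\delta$ small and $k$ large. We take $\delta$ so small that the errors $O(\delta^2)$ in \eqref{field} are negligible with respect to $r$. We claim that $\F$ has a critical point in $\N:=\N'\cap\{|\Xi|\leq r\}$.

\stp{\ref{sec:mult}.1} For $\xi\in X$ with $|\xi|\leq2r$, follow the flow of $Y_\xi$ from $z_0$. Recall that $\Xi(z_0)=o(1)$ and $\F(z_0)=o(1)$. At time $\lambda\in[0,1]$, and as long as the flow exists, \eqref{field} gives
$$|\Xi-\lambda\xi|\leq\frac r2,\qquad\F\leq-\frac{\lambda^2}2\mathcal Q(\xi,\xi)+C\delta^2r+o(1)\leq r^2 .$$
The trajectory stays in $\N'$, so it exists up to time $1$. Its end point $\Gamma(\xi)\in\N'$ is continuous in $\xi$, and $|\Xi(\Gamma(\xi))-\xi|\leq r/2$.

\stp{\ref{sec:mult}.2} Suppose that $\F$ has no critical point in $\N$. At a point of $\N$ where $|\Xi|=r$, the vector $Y_\Xi$ strictly decreases $\F$ and strictly increases $|\Xi|$, by \eqref{field}. A partition of unity gives a smooth vector field $Y$ near $\N$ such that
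$$d\F(Y)<0\ \hbox{ on }\N,\qquad d|\Xi|^2(Y)>0\ \hbox{ on }\N\cap\{|\Xi|=r\}.$$
Since $\N$ is compact, every trajectory of $Y$ starting in $\N$ leaves it in finite time. It can only do so through $\{|\Xi|=r\}$, and it does so transversally. The value of $\Xi$ at the exit point is therefore a continuous map $\hat\Xi:\N\to X\setminus\{0\}$, equal to $\Xi$ where $|\Xi|=r$. We extend it by $\Xi$ to $\N'$.

Then $\hat\Xi\circ\Gamma$ is continuous and has no zero on the ball $\{|\xi|\leq2r\}$. On the boundary of this ball, it is within $r/2$ of the identity. This contradicts Brouwer's theorem, and proves the claim.

\stp{\ref{sec:mult}.3} By Proposition \ref{prop:poho}, the critical point gives a solution $u_k=v-V+\phi$ of \eqref{Y}. By Lemma \ref{lem:geo}, a subsequence of the chains converges to some $(v_\infty,\gamma)\in\SS$. Since $|\phi|\leq Cw$, we have $u_k(x_i)\to-\infty$, while $u_k\to v_\infty>0$ locally uniformly in $M\setminus\gamma$. This holds for every such subsequence, so $u_k$ changes sign for all large $k$. Finally, $\F$ is bounded on $\N$ and $m_k=k(1+o(1))$. Hence $I(u_k)=I_0+kI_*+(c_0+o(1))k^{1-a}$.\qed

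\medskip\noindent{\bf Proof of Theorem \ref{th:1}:} If $M$ is not simply connected, we apply Theorem \ref{th:3} in case (A). A closed simply connected locally conformally flat manifold is conformal to the round sphere, by Kuiper's theorem \cite{Ku}. There, the conclusion is Ding's theorem \cite{Di}.\qed

\section{Proof of the generic result}\label{sec:gen}
\noindent{\bf Proof of Theorem \ref{th:2}:} By Theorem \ref{th:3}, it suffices to show that (B) is open and dense among Yamabe-positive metrics. We work with metrics of class $H^N$, for arbitrary large $N$. Condition (B) is open by the implicit function theorem. Density in every $H^N$ then gives density in $C^\infty$.

\stp{\ref{sec:gen}.1} We claim that the metrics with a nondegenerate positive solution are dense. Suppose that $(g,v)\mapsto L_gv-v^p$ is not a submersion at one of its zeros, with $v>0$. Then the adjoint of the linearized scalar curvature of $g_v$ has a kernel. That is, some $\varphi\not\equiv0$ satisfies
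$$\nabla^2\varphi=\varphi\Big({\rm Ric}-\frac{S}{n-1}g_v\Big)$$
in the metric $g_v$ (see \cite{FM}). Taking the trace gives $-\Delta\varphi=\frac S{n-1}\varphi$, so $\varphi$ changes sign. Along geodesics the equation is a linear ODE, so $\nabla\varphi\neq0$ on $\{\varphi=0\}$. This set is thus a totally geodesic hypersurface. By the Codazzi equation, its unit normal $\nu$ satisfies
$${\rm Weyl}(\nu,X_1,X_2,X_3)=0\quad\hbox{for all }X_1,X_2,X_3\perp\nu .$$
This condition is conformally invariant. For fixed $\nu$, it consists of $\frac13(n^2-1)(n-3)\geq n+1$ independent linear conditions on the Weyl tensor. By Thom's transversality theorem, for an open dense set of metrics it defines a submanifold of the unit tangent bundle of dimension at most $n-2$. For these metrics, no such hypersurface exists, and the map is a submersion at its zeros. By the Sard-Smale theorem, for a dense set of metrics all positive solutions are nondegenerate. At least one exists, which proves the claim.

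\stp{\ref{sec:gen}.2} Fix such a metric. For $g$ near it, let $v(g)$ be the continuation of the nondegenerate solution, and let $\hat g:=g_{v(g)}$. The first variations of $\hat g$ are the tensors $\beta+\varphi\hat g$. Here $\beta$ is arbitrary, and $\varphi$ solves an invertible second-order elliptic equation with right side
$$DS(\beta)={\rm div}\,{\rm div}\,\beta-\Delta\,{\rm tr}\,\beta-\langle{\rm Ric},\beta\rangle .$$
Let $\gamma$ be a prime closed geodesic of $\hat g$. Let $\psi$ be a normal field supported in a short arc that avoids the finitely many multiple points of $\gamma$. In Fermi coordinates $(\lambda,y)$, set
$$\beta_\epsilon:=\chi(y/\epsilon)\,\langle\psi(\lambda),y\rangle\Big(d\lambda^2-\frac{|dy|^2}{n-2}\Big).$$
The terms of size $1/\epsilon$ cancel in $DS(\beta_\epsilon)$. So $DS(\beta_\epsilon)$ is bounded, with shrinking support, and the corresponding $\varphi_\epsilon$ tends to $0$ in $C^1$. The induced variation of the geodesic curvature of $\gamma$ therefore tends to $-\psi/2$. Hence the variations of $g$ produce a subspace of normal fields that is dense in $L^2$.

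The Jacobi operator is Fredholm of index $0$. It follows that the pairs $(g,\gamma)$, with $\gamma$ an unparametrized prime closed geodesic of $\hat g$, form a manifold whose projection to the metrics has index $0$. The dense subspace above meets the range of the Jacobi operator in a dense subspace of that range. So the $\gamma$-components of tangent vectors to this manifold are dense among normal fields of class $H^2$. In particular, the points of $\gamma$ at two distinct parameters can be moved independently.

The pairs with a marked double point therefore form a manifold whose projection has index $2-n<0$. By the Sard-Smale theorem, for a dense set of $g$, all prime closed geodesics of $\hat g$ are nondegenerate and simple. At least one exists, by the Lyusternik-Fet theorem \cite{LF}. This gives (B).\qed

\section{Appendix A: The Hessian of a straight chain}\label{sec:app}
\pf{Lemma \ref{lem:Q}} For $\theta\in\frac{2\pi}k\mathbb Z\cap(-\pi,\pi]$, let
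$$\hat t(\theta):=k^{-1/2}\sum_{l=1}^kt_le^{-{\rm i}l\theta},\qquad\hat s(\theta):=k^{-1/2}\sum_{l=1}^ks_le^{-{\rm i}(l+1/2)\theta}.$$
Then $\hat s(0)=0$, and the Fourier transform of $\sigma_{\cdot j}$ is $e^{{\rm i}j\theta/2}\frac{\sin(j\theta/2)}{j\sin(\theta/2)}\hat s(\theta)$. With $G(\theta):=\sum_{j\geq1}j^{-a-2}(1-\cos j\theta)$, Parseval's identity gives
$$Q=\sum_\theta\Big(q_1|\hat t|^2-2q_2\,{\rm Re}(\hat t\,\overline{\hat s})+q_3|\hat s|^2\Big),$$
where
$$q_1=G'',\qquad q_2=\frac{aG'}{2\sin(\theta/2)},\qquad q_3=\frac{a(a+1)G}{4\sin^2(\theta/2)} .$$
These functions are even and extend continuously to $[-\pi,\pi]$. We have $q_3\geq a(a+1)/2$ and $q_1(0)=\zeta$.

We claim that $q_2^2-q_1q_3>0$ on $[0,\pi]$. This is the inequality on which the nondegeneracy theorem of \cite{MW} rests. At $\theta=0$, the left side equals $\zeta^2a(a-1)/2>0$. For $0<\theta<\pi$,
$$-G'''(\theta)=\sum_{j\geq1}\frac{\sin j\theta}{j^{a-1}}=\frac1{(a-2)!}\int_0^\infty\frac{\lambda^{a-2}\sin\theta}{2(\cosh\lambda-\cos\theta)}\,d\lambda>0 .$$
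Thus $(G'^2-2GG'')'=-2GG'''>0$, and $G'^2-2GG''>0$ on $(0,\pi]$. The claim follows, since
$$aG'^2-(a+1)GG''\geq\frac{a+1}2\big(G'^2-2GG''\big).$$

Choose $\theta_0>0$ such that $q_1\geq\zeta/2$ on $[0,\theta_0]$. Let $E_1$ be defined by $\hat s=0$ for $|\theta|\leq\theta_0$, and $\hat t=0$ for $|\theta|>\theta_0$. Let $E_2$ be defined by $\hat t=q_2\hat s/q_1$ for $|\theta|\leq\theta_0$, and $\hat s=q_2\hat t/q_3$ for $|\theta|>\theta_0$. Completing the square at each frequency gives the assertions on $Q$ and on the projections. On $E_1$, the component $s$ has only frequencies $|\theta|>\theta_0$, so that $|\nu|\leq|s|/(2\sin(\theta_0/2))$.\qed

\end{document}
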